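\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjec}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bH}{\mathbf H}
\newcommand{\om}{\omega}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\jb}[1]{\langle #1\rangle}

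\title{The Large Time Behavior of the Photon Number in Non-relativistic Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an atom or molecule minimally coupled to the quantized electromagnetic field. The photons are massless, there is no infrared regularization, and the coupling strength is arbitrary. Below the ionization threshold, we prove that the expected number of photons is bounded uniformly in time if it is finite initially. The same holds for the soft photon moments $\dG(|k|^{-\rho})$, $0\le\rho<2$. The best earlier bound on the photon number in this model grew like $t^{2/5}$. The proof uses an exterior flux identity and an iteration over dyadic phase-space scales, and has parallels with work of Liu and Soffer on nonlinear Schr\"odinger equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

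This paper concerns the solutions $\psi_t=e^{-it\bH}\psi$ of the Schr\"odinger equation for the standard model of non-relativistic QED,
\begin{equation}\label{model}
\bH=\sum_{l=1}^{\nu}\Big(\big(p_l+\phi(G_{x_l})\big)^2+c\,\sigma_l\cdot\phi(\operatorname{curl}G_{x_l})\Big)+V(x)+H_f .
\end{equation}
The Hilbert space is $\cH=\cH_{el}\otimes\cF$. Here $\cH_{el}$ is the $\nu$-fold tensor power of $L^2(\R^3;\mathbb C^2)$, or its antisymmetric subspace, and $\cF$ is the symmetric Fock space over $\fh=L^2(\R^3\times\{1,2\})$. We write $p_l=-i\nabla_{x_l}$, $\om=|k|$, $H_f=\dG(\om)$, $N=\dG(1)$ and $\phi(f)=a(f)+a^*(f)$. The $\sigma_l$ are Pauli matrices, $c\in\R$, and
\[
G_y(k,\tau)=\kappa(k)|k|^{-1/2}\varepsilon_\tau(k/|k|)e^{-ik\cdot y},
\]
with real orthonormal polarization vectors $\varepsilon_\tau\perp k$. We make three assumptions.

(H1) $V$ is real, permutation symmetric, and infinitesimally bounded with respect to $p^2=-\Delta_x$.

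(H2) The ultraviolet cutoff $\kappa$ is a real, even Schwartz function.

(H3) $\psi\in D(N^{1/2})\cap\Ran 1_{(-\infty,\lambda]}(\bH)$, where $\lambda$ is smaller than the ionization threshold
\[
\Sigma=\lim_{r\to\infty}\inf\{\jb{\xi,\bH\xi}:\ \xi\in D(\bH),\ \|\xi\|=1,\ \xi(x)=0\text{ for }|x|<r\}.
\]

The main examples are atoms and molecules with Coulomb forces and static nuclei.

\medskip
\noindent{\bf Comment on the model.} The charge of the electron is contained in $\kappa$, which may be arbitrarily large and need not vanish at $k=0$. We assume no Fermi golden rule and nothing about the eigenvalues of $\bH$.
\medskip

We prove the following theorem.

\begin{thm}\label{main}
Assume (H1), (H2), and let $\lambda<\Sigma$ and $0\le\rho<2$. There is a constant $C$ such that the following bounds hold for every $\psi$ satisfying (H3) and every $t\in\R$.
\begin{enumerate}
\item The expected photon number is bounded:
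\begin{equation}\label{Nbound}
\|N^{1/2}\psi_t\|\le\|N^{1/2}\psi\|+C\|\psi\|^{1/2}\|(N+1)^{1/2}\psi\|^{1/2}.
\end{equation}
\item The soft photon moments are bounded:
\[
\|\dG(\om^{-\rho})^{1/2}\psi_t\|\le\|\dG(\om^{-\rho})^{1/2}\psi\|+C\|(N+1)^{1/2}\psi\|.
\]
\item Photons do not accumulate at zero frequency: for all $\delta>0$,
\[
\|\dG(1_{\om\le\delta})^{1/2}\psi_t\|\le\|\dG(1_{\om\le\delta})^{1/2}\psi\|+C\delta^{\rho/2}\|(N+1)^{1/2}\psi\|.
\]
\end{enumerate}
\end{thm}

We recall the history of the question. Conservation of energy bounds the number of photons with frequency above any fixed $\delta>0$. It does not prevent an atom from emitting more and more photons of lower and lower frequency. The difficulty is absent for massive bosons or with an infrared cutoff. The scattering theory of those models is due to Derezi\'nski and G\'erard \cite{DG} and to Fr\"ohlich, Griesemer and Schlein \cite{FGS}. Spohn \cite{Sp} treated massless photons for a weakly anharmonic oscillator in the dipole approximation.

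For general massless models, G\'erard \cite{Ge} obtained bounds which grow like a power of $t$. For the standard model, Bony, Faupin and Sigal \cite{BFS} proved
\[
\jb{\psi_t,N\psi_t}\lesssim t^{2/5},\qquad \jb{\psi_t,\dG(\om^{-1})\psi_t}\lesssim t^{4/5};
\]
see \cite[Section 1]{FS}. De Roeck and Kupiainen \cite{DK1,DK2} proved time-independent bounds for the spin-boson model, by a cluster expansion which requires weak coupling and the Fermi golden rule. These bounds were used in \cite{DGK}.

For the standard model, Faupin and Sigal formulated the uniform bounds on $N$ and on $\dG(\om^{-1})$ as hypotheses \cite[(1.11), (1.12)]{FS}. They identified them as the remaining obstacle in Rayleigh scattering, and they credit Fr\"ohlich with stressing the question. In 2026 Griesemer and Ku{\ss}maul \cite{GK} announced that a weaker condition on the distribution of $N$ is necessary and sufficient for asymptotic completeness, and reported that control of the soft photons was still missing. Theorem~\ref{main} proves the uniform bounds themselves, at every coupling.

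Our approach has parallels with the work of Liu and Soffer \cite{LS} on nonlinear Schr\"odinger equations. There, too, the only a priori information is an energy bound, and the obstacle is a channel at zero frequency. They derive propagation estimates for incoming and outgoing waves in the exterior of the interaction region. They then microlocalize down to the scale where distance times frequency is of order one, and iterate, so that the error in one estimate is controlled by the positive term in another. Here we work in Fock space. No result of \cite{LS} is used.

The exterior estimate here is an identity. It shows that the photon number can grow only through $\int\|R\psi_t\|^2dt$, where $R$ is an {\bf emission operator}. The energy controls the contribution of frequencies above $\delta$. For the rest we prove an inequality of the form
\[
\text{soft emission rate}\ \lesssim\ \delta\times\text{radiation near the atom},
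\]
whose right side can be absorbed after integration in time. The main difficulty is that no error $\epsilon\|\psi\|^2$ is allowed in this inequality, since it would integrate to $\epsilon t$. Every localization of the photons makes such an error, because bound states carry a slowly decaying photon cloud. We remove the errors by using all dyadic scales at once, with a family of exactly nested projections.

\begin{rem}
Several tools come from other work. The partition of Fock space is from \cite{DG}. The radial position variable on the whole line goes back to Jak\v si\'c and Pillet \cite{JP} and is used in \cite{Ge}. The flux identity is a form of the input-output relation of quantum optics \cite{GC}. The telescoping expansion \eqref{telescope} is suggested by the relative boundedness argument of Bravyi, Hastings and Michalakis \cite{BHM} for frustration-free spin systems.
\end{rem}

\section{Notations and Preliminaries}

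\subsection{Notations}
The map $f\mapsto\om f(\om\hat k,\tau)$ identifies $\fh$ with $L^2(\R_+,d\om;\fg)$, where $\fg=L^2(S^2\times\{1,2\})$. Extending by zero, we regard $\fh$ as a subspace of $\fe=L^2(\R;\fg)$, with orthogonal projection $\Pi_\infty$. The radial position $u\in\R$ is defined by
\[
\check f(u)=(2\pi)^{-1/2}\int e^{i\om u}f(\om)\,d\om,\qquad (e^{is\om}f)^\vee(u)=\check f(u+s).
\]
Thus $u>0$ is outgoing and $u<0$ is incoming. Functions of $u$ act on $\fe$ through this transform. We put $\jb u=(1+u^2)^{1/2}$ and $\|f\|_\om=\|(1+\om^{-1/2})f\|$, and we omit identity factors in tensor products.

For $\psi\in D(H_f^{1/2})$, $a\psi$ denotes the function $\om\mapsto a(\om)\psi\in\fg\otimes\cH$. We have $\|\om^{1/2}a\psi\|=\|H_f^{1/2}\psi\|$ and, more generally,
\[
\|Za\psi\|^2=\jb{\psi,\dG(Z^*Z)\psi}.
\]
If $Z\om^{-1/2}$ is bounded, then $Za$ is defined on all of $D(H_f^{1/2})$. The Fock space over $\fh\oplus\fh$ is identified with $\cF\otimes\cF$, and $\Omega$ is the vacuum.

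It is enough to treat $1<\rho<2$, as will be clear at the end of Section~\ref{sec:iter}. We fix such a $\rho$ and choose $\theta<1$ and $\beta$ with
\begin{equation}\label{param}
b:=\frac{3-\rho}2\in\Big(\frac12,1\Big),\qquad \frac12<\beta<\alpha:=\theta b .
\end{equation}
For a smooth function $m$ on $(0,\infty)$ let
\[
[m]=\max_{0\le j\le3}\ \sup_{\om>0}\ (1+\om^{-\rho/2})^{-1}|\om^jm^{(j)}(\om)| .
\]
We fix $\lambda'\in(\lambda,\Sigma)$ and a smooth $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For test functions of the energy we write $\chi(y)=\int\hat\chi(r)e^{-iry}dr$. Constants may depend on the model and on these choices.

\subsection{Basic estimates}
We use two published results.

\begin{prop}[\cite{HH}]\label{sa}
Under (H1) and (H2), $\bH$ is self-adjoint and bounded below on $D(p^2+H_f)$.
\end{prop}

\begin{prop}[{\cite[Theorem 1]{Gr}}]\label{exp}
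If $\lambda'+\gamma^2<\Sigma$, then $e^{\gamma|x|}1_{(-\infty,\lambda']}(\bH)$ is bounded.
\end{prop}

We also use the standard field bounds \cite[Lemma 1]{HH}
\begin{equation}\label{field}
\|\phi(f)\xi\|\lesssim\|f\|_\om\|(H_f+1)^{1/2}\xi\|,\qquad
\|\phi(f)\phi(h)\xi\|\lesssim\|f\|_\om\|h\|_\om\|(H_f+1)\xi\|.
\end{equation}

\begin{lem}\label{Gamma}
Let $Z,Z'$ be contractions between two spaces, each equal to $\fh$ or $\fh\oplus\fh$. Suppose $\|\om Zf\|\le K\|\om f\|$. Then $\|H_f\Gamma(Z)\xi\|\le K\|H_f\xi\|$. If $Z$ is also an isometry, then
\[
\|(\Gamma(Z)-\Gamma(Z'))\xi\|^2\le2K^{1/2}\|\om^{-1/2}(Z-Z')\om^{-1/2}\|\,\|H_f^{1/2}\xi\|^2 .
\]
\end{lem}

\begin{proof}
Interpolation gives $Z^*\om Z\le K\om$, so $\Gamma(Z)^*H_f\Gamma(Z)\le KH_f$. On each sector $H_f^2=\sum_j\om_j^2+\sum_{j\ne j'}\om_j\om_{j'}$, and the first claim follows term by term.

For the second claim, change one tensor factor at a time from $Z$ to $Z'$ and apply Cauchy--Schwarz. This gives
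\[
|\jb{\zeta,(\Gamma(Z)-\Gamma(Z'))\xi}|\le\|\om^{-1/2}(Z-Z')\om^{-1/2}\|\,\|H_f^{1/2}\zeta\|\,\|H_f^{1/2}\xi\|.
\]
Take $\zeta=\Gamma(Z)\xi$. Since $\|\Gamma(Z')\xi\|\le\|\zeta\|$, we have $\|\zeta-\Gamma(Z')\xi\|^2\le2\operatorname{Re}\jb{\zeta,\zeta-\Gamma(Z')\xi}$.
\end{proof}

Let $\cD$ be the space of vectors for which all the norms $\|\xi\|_{(j)}=\|(p^2+H_f+1)\jb x^j\xi\|$ are finite. It is a core for $\bH$. The projection $1_{(-\infty,\lambda']}(\bH)$ maps $\cH$ continuously into $\cD$. Indeed, for $w=\jb x^j(1+\epsilon\jb x)^{-j}$ the operator $[\bH,w]w^{-1}$ is infinitesimally $\bH$-bounded, uniformly in $\epsilon>0$. Hence $\|\bH w\xi\|\lesssim\|w\bH\xi\|+\|w\xi\|$. Now apply Propositions~\ref{sa} and~\ref{exp} and let $\epsilon\to0$.

\subsection{The Pauli--Fierz transformation}
Let $\Lambda_x=\sum_lx_l\cdot G_0$, $U=e^{i\phi(\Lambda_x)}$ and $H=U\bH U^*$. The commutation relations give
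\begin{equation}\label{PF}
U^*aU=a+i\Lambda_x,\quad Up_lU^*=p_l-\phi(G_0),\quad UH_fU^*=H_f+\phi(-i\om\Lambda_x)+\|\om^{1/2}\Lambda_x\|^2 .
\end{equation}
Since $\kappa$ is even, $U$ commutes with $\phi(G_y)$ and with its curl. By \eqref{field} and \eqref{PF}, $U^{\pm1}$ act continuously on $\cD$. On $\cD$ we have $H=I(g)+H_f$, where
\[
I(g)=\sum_l\big(v_l^2+c\,\sigma_l\cdot\phi(g_l')\big)+\phi(g'')+V+\|\om^{1/2}\Lambda_x\|^2,\qquad v_l=p_l+\phi(g_l),
\]
and $g_l=G_{x_l}-G_0$, $g_l'=\operatorname{curl}G_{x_l}$, $g''=-i\om\Lambda_x$. Note that $\operatorname{div}_{x_l}g_l=0$. Each component $g_x$ of these coupling functions is continuous in $x$ and satisfies
\begin{equation}\label{coupling}
g_x(\om)=\om^{3/2}\tilde g_x(\om),\qquad\|\partial_\om^j\tilde g_x(\om)\|_\fg\le C_{j,M}\jb x^{j+1}\jb\om^{-M}\quad\text{for all }j,M .
\end{equation}

Until the last step of the proof we work with $H$, and $\psi_t=e^{-itH}\psi$. We put
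\[
E=1_{(-\infty,\lambda']}(H),\qquad \cH_\lambda=\Ran1_{(-\infty,\lambda]}(H).
\]
Then $E:\cH\to\cD$ is continuous. This is the only a priori bound that we use.

\section{Exterior Propagation Estimates}

Define $\cG:\cD\to\fh\otimes\cH$ by
\[
\cG=\sum_l(2g_l\cdot v_l+c\,\sigma_l\cdot g_l')+g''.
\]
Then $aH=(H+\om)a+\cG$ as forms on the core $\cD$, after pairing with any $f\in C_c^\infty((0,\infty);\fg)$. Duhamel's formula gives, for $\psi\in E\cH$,
\begin{equation}\label{pull}
\cE_t\psi:=e^{it(H+\om)}a\psi_t-a\psi=-i\int_0^te^{is(H+\om)}\cG\psi_s\,ds .
\end{equation}
Our task is to bound $\cE_t\psi$ uniformly in $t$.

For $[m]<\infty$ put $\cG_m(u)\xi=(m\cG\xi)^\vee(u)\in\fg\otimes\cH$ and $\cJ_m(s,u)=e^{isH}\cG_m(u)e^{-isH}$. The subscript is dropped when $m=1$.

\begin{lem}\label{decay}
$E\cG_m(u)$ extends from $\cD$ to a bounded operator on $\cH$, and
\[
\|\cG_m(u)E\|+\|E\cG_m(u)\|\lesssim[m]\jb u^{-1-b},\qquad \|\cG(u)E\|+\|E\cG(u)\|\lesssim\jb u^{-5/2}.
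\]
\end{lem}

\begin{proof}
By \eqref{coupling}, $\|\partial_\om^j(mg_x)\|_\fg\lesssim[m]\jb x^4\om^{b-j}\jb\om^{-4}$ for $j\le3$. For $|u|\ge1$, split the Fourier integral smoothly at $\om=1/|u|$ and integrate by parts three times in the outer part. This gives
\begin{equation}\label{gcheck}
\|(mg_x)^\vee(u)\|_\fg\lesssim[m]\jb x^4\jb u^{-1-b}.
\end{equation}
For $m=1$ the same holds with $3/2$ in place of $b$. The operators $\jb x^4E$ and $\jb x^4v_lE$ are bounded. For $E\cG_m(u)$ we use in addition that $(mg_l)^\vee\cdot v_l=v_l\cdot(mg_l)^\vee$, because the divergence vanishes.
\end{proof}

We correct the annihilation operator by integrating the source along the half ray which points away from the atom. Define
\begin{gather*}
(T_m\psi)^\vee(u)=-i\int_0^{\pm\infty}\cJ_m(s,u+s)\psi\,ds\quad(\pm u>0),\qquad \fa=a+T,\\
R_m=-i\int_\R\cJ_m(s,s)\,ds,\qquad R_m(t)=e^{itH}R_me^{-itH}=-i\int_\R\cJ_m(s,s-t)\,ds,\\
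\cR\psi=\big(e^{-t}R(t)\psi\big)_{t\ge0}\in L^2(\R_+;\fg\otimes\cH).
\end{gather*}
By Lemma~\ref{decay}, for $\psi\in E\cH$,
\begin{equation}\label{Tdecay}
\|(T_m\psi)^\vee(u)\|\lesssim[m]\jb u^{-b}\|\psi\|,\qquad\|(T\psi)^\vee(u)\|\lesssim\jb u^{-3/2}\|\psi\|.
\end{equation}
Since $b>1/2$, $T_mE$ is bounded from $\cH$ to $\fe\otimes\cH$. In the same way, for $X=T_m$ or $R_m$, both $XE$ and $EX$ are bounded operators on $\cH$, of norm $O([m])$. The operators $\cR E$ and $E\cR$ are bounded as well.

\begin{prop}[Flux identity]\label{flux}
Let $\psi\in E\cH$.
\begin{enumerate}
\item For $t\ge0$,
\begin{equation}\label{fluxid}
m\,\cE_t\psi=T_m\psi-e^{it(H+\om)}T_m\psi_t+Y,\qquad \check Y(u)=1_{(-t,0)}(u)R_m(-u)\psi .
\end{equation}
In particular $\|Y\|^2=\int_0^t\|R_m\psi_s\|^2ds$.
\item $(1-E)\fa\psi=0$ and $(1-E)R_m\psi=0$.
\item If $Z_k$ are uniformly bounded operators on $\fe$ and $Z_k\to0$ strongly, then $\|Z_kTE\|\to0$.
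\end{enumerate}
\end{prop}

\begin{proof}
(1) In the variable $u$, each of $m\cE_t\psi$, $e^{it(H+\om)}T_m\psi_t$ and $T_m\psi$ is an integral of $-i\cJ_m(s,u+s)\psi$ in $s$. The integrals run from $0$ to $t$, from $t$ to $\operatorname{sgn}(u+t)\infty$, and from $0$ to $\operatorname{sgn}(u)\infty$, respectively. The first two add up to the third unless $-t<u<0$. In that case the difference is the integral over $\R$, which is $R_m(-u)\psi$.

(2) Let $\lambda''>\lambda'$. Choose $\chi_1\in C_c^\infty(-\infty,\lambda'')$ with $\chi_1(H)E=E$, and put $E^\sharp=1_{[\lambda'',\infty)}(H)$. Solving \eqref{pull} for $a\psi_r$ and integrating against $\hat\chi_1(r)$ gives
\[
a\psi=\chi_1(H+\om)a\psi+K\psi,\qquad K\psi=-i\int\hat\chi_1(r)\int_0^re^{-i(r-s)(H+\om)}\cG\psi_s\,ds\,dr .
\]
Since $\om\ge0$, we have $E^\sharp a\psi=E^\sharp K\psi$. The function $(mK\psi)^\vee(u)$ is continuous, and it is $O(\jb u^{-1-b}\|\psi\|)$ by Lemma~\ref{decay}. Now \eqref{pull} yields
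\[
E^\sharp e^{itH}(mK\psi_t)^\vee(u+t)=E^\sharp(mK\psi)^\vee(u)-iE^\sharp\int_0^t\cJ_m(s,u+s)\psi\,ds .
\]
The left side tends to zero as $t\to\pm\infty$. For $m=1$ and $\pm u>0$ this gives $E^\sharp\fa\psi=0$. Subtracting the two limits at $u=0$ gives $E^\sharp R_m\psi=0$. Let $\lambda''\downarrow\lambda'$.

(3) $TE$ is an integral in $s$ of operators of norm $O(\jb s^{-2})$. Each of these is a finite sum of terms $e^{isH}w_xO$. Here $O$ is bounded, and $w_x\in\fe$ is given by $\check w_x(u)=\jb x^{-2}1_{su>0}\check g_x(u+s)$. The map $x\mapsto w_x$ is continuous and tends to zero at infinity, so its range is precompact. Hence $\sup_x\|Z_kw_x\|\to0$. Dominated convergence in $s$ finishes the proof.
\end{proof}

\section{Phase Space Operators and Commutator Estimates}

\subsection{The near zones}
Let $L_n=2^n$ and $\ell_n=n^{12}L_n$. Let $\fh_n\subset\fh$ consist of the functions $\om^{3/2}q(\om)$, where $q:[0,\infty)\to\fg$ is continuous, vanishes on $[L_n^2,\infty)$, and is a polynomial of degree at most $n^2$ on each cell $[j/L_n,(j+1)/L_n]$. Each $\fh_n$ is the tensor product of $\fg$ with a finite dimensional space, and $\fh_n\subset\fh_{n+1}$. Let $\Pi_n$ be the orthogonal projection of $\fe$ onto $\fh_n$, and let $\Pi_n^\perp=\Pi_\infty-\Pi_n$.

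Roughly, $\fh_n$ describes photons within distance $L_n$ of the atom. At frequencies of order $1/L_n$ it is adapted to the factor $\om^{3/2}$ in \eqref{coupling}. This makes the errors below $O(L_n^{-\infty})$, that is, $O(L_n^{-M})$ for every $M$.

\begin{lem}\label{zones}
\begin{enumerate}
\item For $f\in\fh_n$ and $0\le\gamma\le1$, $\|\jb u^\gamma f\|+\|\om^{-\gamma}f\|\lesssim\ell_n^\gamma\|f\|$.
\item Let $q$ be smooth on $[0,\infty)$, with values in $\fg$ or $\fg\otimes\cH$, and zero on $[L_n^2,\infty)$. For $2\le D\le n$,
\[
\|\Pi_n^\perp\om^{3/2}q\|_\om\le C_DL_n^{5-D}\|q^{(D)}\|_\infty .
\]
\item Uniformly for $|s|\le2L_n^\theta$, we have $\|\om^{-1/2}\Pi_n^\perp e^{is\om}\Pi_{n-1}\|=O(L_n^{-\infty})$. Also, for every $M$ there is $j$ such that
\[
\|\Pi_n^\perp e^{is\om}g_x\|_\om\le C_ML_n^{-M}\jb x^j .
\]
The last bound also holds for any fixed $f\in C_c^\infty((0,\infty);\fg)$ in place of $g_x$. In particular $\Pi_n\to\Pi_\infty$ strongly.
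\end{enumerate}
\end{lem}

\begin{proof}
(1) We may take $f$ scalar, and we rescale the cells to unit length. Let $P$ be a polynomial of degree $d$ on $[0,1]$. Markov's inequality says $\sup|P'|\le2d^2\sup|P|$. Hence $|P|\ge\frac12\sup|P|$ on an interval of length $\gtrsim d^{-2}$.

On a cell $[j,j+1]$ with $j\ge1$ we have $\om^{3/2}\simeq j^{3/2}$, so these facts give $\|f'\|\lesssim n^6\|f\|$ there. On $[0,1]$ write $f(\om)=P(\sqrt\om)$, where $P$ has degree $d\le2n^2+3$ and $P'(0)=0$. Then
\[
\sup|f'|\le\sup|P''|\lesssim d^4\sup|P|\lesssim d^6\Big(\int_0^1|P(y)|^2y\,dy\Big)^{1/2}\lesssim d^6\|f\|_{L^2(0,1)}.
\]
Undoing the scaling gives $\|f'\|\lesssim\ell_n\|f\|$. Since $f$ is continuous and $f(0)=0$, its extension by zero lies in $H^1(\R)$. This and Hardy's inequality prove the case $\gamma=1$. Interpolation gives the rest.

(2) Interpolate $q$ on each cell at $D$ equally spaced points, including the endpoints. The interpolant $q_1$ is continuous, $\om^{3/2}q_1$ lies in the range of $\Pi_n$, and $\|q-q_1\|_\infty\le C_DL_n^{-D}\|q^{(D)}\|_\infty$. Moreover $\|\om^{3/2}1_{[0,L_n^2]}\|_\om\lesssim L_n^4$. By (1), $\|\Pi_n^\perp h\|_\om\lesssim L_n\|h\|_\om$.

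(3) Let $q_s$ be the same interpolant of $e^{is\om}$. Then $|e^{is\om}-q_s|\le C_DL_n^{-(1-\theta)D}$. For $n\ge D$ we have $q_s\fh_{n-1}\subset\fh_n$, because $(n-1)^2+D\le n^2$. Together with (1) this gives the first bound. For the second, apply (2) to $q=e^{is\om}\chi_0(\om/L_n^2)\tilde g_x$ and use the decay in \eqref{coupling} for the remainder.
\end{proof}

Write $\Pi_n\fa=\Pi_na+\Pi_nT$. By Lemma~\ref{zones}(1), $\dG(\Pi_n)\lesssim\ell_nH_f$. Also $(\dG(\Pi_n)+1)^{-1/2}\Pi_na$ is a contraction. Hence
\begin{equation}\label{Pia}
\|\Pi_n\fa E\|+\|E\Pi_n\fa\|\lesssim\ell_n^{1/2}.
\end{equation}

\subsection{Far operators}

\begin{defin}
A contraction $B$ on $\cF=\cF(\fh_n)\otimes\cF(\Pi_n^\perp\fh)$ is a {\bf far operator of level $n$} if it acts only on the second factor, and both $B$ and $B^*$ have norm at most $L_n^{12}$ on $D(H_f)$. We write $B_s=e^{-isH_f}Be^{isH_f}$.
\end{defin}

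Here are the examples we need. Let $J_n=(\Pi_n,\Pi_n^\perp):\fh\to\fh\oplus\fh$. It is an isometry. Since $\|\om\Pi_n\om^{-1}\|\lesssim L_n^2\ell_n$, Lemma~\ref{Gamma} applies to $J_n$ and $J_n^*$ with $K=CL_n^4$. For $F\in\cF$ put
\[
B^F\xi=\Gamma(J_n)^*(\xi\otimes F).
\]
In the factorization above, $B^F=1\otimes|\Gamma(\Pi_n^\perp)F\rangle\langle\Omega|$. Let $\|F\|\le1$, and split $F=F'+F''$ with $F'=1_{[0,L_n^7]}(H_f)F$. By Lemma~\ref{Gamma}, for large $n$,
\begin{equation}\label{split}
B^{F'}\text{ is a far operator of level }n,\qquad\|EB^{F''}\|\le L_n^{-7}\|H_f\Gamma(J_n)E\|\lesssim L_n^{-3}.
\end{equation}

\begin{prop}\label{comm}
The following bounds hold uniformly for far operators $B$ of level $n$ and $|r|,|s|\le L_n^\theta$.
\begin{enumerate}
\item $\|(e^{-isH}B_r-B_{r+s}e^{-isH})E\|=O(L_n^{-\infty})$.
\item Let $X$ be $\Pi_{n-1}\fa$, or $\cR$, or $R_m$ with $[m]\le1$. Then $\|EXB_rE-EB_rXE\|\lesssim L_n^{-\alpha}$.
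\end{enumerate}
\end{prop}

\begin{proof}
(1) The operator $B_s$ preserves $\cD$, and $\|B_s\xi\|_{(j)}\lesssim L_n^{12}\|\xi\|_{(j)}$. For $\psi\in E\cH$,
\[
\frac d{ds}e^{isH}B_{r+s}\psi_s=ie^{isH}[I(g),B_{r+s}]\psi_s .
\]
Put $g^s=e^{-is\om}\Pi_ne^{is\om}g$. Define $I(g^s)$ by replacing the coupling functions in $I(g)$ and keeping the scalar terms. Then $B_s$ commutes with $I(g^s)$.

The functions $g_l^s$ are divergence free. So $I(g)-I(g^s)$ is a sum of terms $2\phi(g_l-g_l^s)\cdot p_l$, terms $\phi(g_l)^2-\phi(g_l^s)^2$, and terms linear in $\phi(g-g^s)$. By \eqref{field} and Lemma~\ref{zones}(3),
\[
\|(I(g)-I(g^s))\xi\|\le C_ML_n^{-M}\|\xi\|_{(j(M))},\qquad|s|\le2L_n^\theta .
\]
Integration in $s$ proves (1).

(2) The only part of $\cG_m(u)$ that acts on $\cF$ is the field $\phi(g_l)$ in $v_l$, and $[\phi(g_l),B_s]=[\phi(g_l-g_l^s),B_s]$. We use (1), then this identity with \eqref{gcheck}, and then the adjoint of (1) for $B^*$. Up to errors of norm $O(L_n^{-\infty})\jb u^{-1-b}$, we obtain
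\begin{align*}
Ee^{isH}\cG_m(u)e^{-isH}B_rE&\approx Ee^{isH}\cG_m(u)B_{r+s}e^{-isH}E\\
&\approx Ee^{isH}B_{r+s}\cG_m(u)e^{-isH}E\approx EB_r\cJ_m(s,u)E .
\end{align*}
For $m=1$ the errors are $O(L_n^{-\infty})\jb u^{-5/2}$.

In the integrals defining $T$ and $R_m(t)$, the region $|s|\le L_n^\theta$ therefore contributes $O(L_n^{-\infty})$ to the commutator. For $|s|>L_n^\theta$ we estimate its two terms separately by Lemma~\ref{decay}. The contribution is
\[
\int_{|s|>L_n^\theta}\jb s^{-2}ds\lesssim L_n^{-\theta}\ \text{ for }T,\qquad
\int_{|s|>L_n^\theta}\jb{s-t}^{-1-b}ds\lesssim\jb t^2L_n^{-\alpha}\ \text{ for }R_m(t).
\]
This proves the claim for $T$, $R_m$ and $\cR$.

Finally, let $\Pi'=e^{-ir\om}\Pi_ne^{ir\om}$. Then $\Pi'a$ commutes with $B_r$, and $\|\Pi_{n-1}(1-\Pi')\om^{-1/2}\|=O(L_n^{-\infty})$ by Lemma~\ref{zones}(3). Hence $\|[\Pi_{n-1}a,B_r]E\|=O(L_n^{-\infty})$.
\end{proof}

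\section{On Non-radiating States}

For $\psi\in E\cH$ we measure the radiation at scale $L_n$ by
\[
\cM_n(\psi)=\|\Pi_n\fa\psi\|+\|\cR\psi\|.
\]
The space of {\bf non-radiating states} is
\[
\cV=\{\varphi\in E\cH:\cM_n(\varphi)=0\text{ for all }n\}.
\]

\subsection{Compactness}

\begin{lem}\label{tight}
Let $\eta_k\in E\cH$ be unit vectors, let $n_k\to\infty$, and suppose $\cM_{n_k}(\eta_k)\to0$. For every $\epsilon>0$ there is a finite rank orthogonal projection $K$ on $\cH$ such that
\[
\limsup_k\|((1-K)\otimes1)\Gamma(J_{n_k})\eta_k\|\le\epsilon .
\]
\end{lem}

\begin{proof}
Let $\pi$ be a finite rank projection on $\fh$, and take
\[
K=1_{[0,M]}(p^2+x^2)\,1_{[0,M]}(N)\,\Gamma(\pi).
\]
Then $1-K\le M^{-1}(p^2+x^2+N)+\dG(1-\pi)$. In the state $\Gamma(J_{n_k})\eta_k$, the expectation of $p^2+x^2$ is bounded. The expectations of $N\otimes1$ and $\dG(1-\pi)\otimes1$ are $\|\Pi_{n_k}a\eta_k\|^2$ and $\|(1-\pi)\Pi_{n_k}a\eta_k\|^2$.

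By the hypothesis and Proposition~\ref{flux}(3), $\Pi_{n_k}a\eta_k=-\Pi_\infty T\eta_k+o(1)$. So the first of these two expectations is bounded. By Proposition~\ref{flux}(3) again, the upper limit of the second is small for a suitable $\pi$. Now take $M$ large.
\end{proof}

\begin{prop}\label{V}
$\cV$ is finite dimensional and is spanned by eigenvectors of $H$. For $\varphi\in\cV$ we have $R_m\varphi=0$ whenever $[m]<\infty$, and
\begin{equation}\label{cloud}
\|\Gamma(J_n)\varphi-\varphi\otimes\Omega\|\lesssim L_n^{-\alpha}\|\varphi\| .
\end{equation}
\end{prop}

\begin{proof}
For every $\varphi\in\cH$,
\begin{equation}\label{cloud0}
\|\Gamma(J_n)\varphi-\varphi\otimes\Omega\|^2=2\jb{\varphi,(1-\Gamma(\Pi_n))\varphi}\longrightarrow0 .
\end{equation}
Suppose $\cV$ contains an infinite orthonormal sequence $\varphi_k$. Choose $n_k\to\infty$ so that $\Gamma(J_{n_k})\varphi_k-\varphi_k\otimes\Omega\to0$. This contradicts Lemma~\ref{tight}. Hence $\dim\cV<\infty$.

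Let $\varphi\in\cV$. Then $\|\Pi_na\varphi\|\le\|T\varphi\|$ for all $n$. By monotone convergence $\varphi\in D(N^{1/2})$, and $\Pi_\infty\fa\varphi=0$. Since $R(s)\varphi=0$ for $s\ge0$, \eqref{fluxid} gives
\begin{equation}\label{transl}
e^{it(H+\om)}\fa\varphi_t=\fa\varphi,\qquad t\ge0 .
\end{equation}
It follows that $\varphi_t\in\cV$ for $t\ge0$. Therefore $\cV$ is spanned by eigenvectors, and from now on we may assume that $\varphi$ is a normalized eigenvector.

By \eqref{transl}, the $L^2$ function $u\mapsto\|(\fa\varphi)^\vee(u)\|$ is translation invariant. So $\fa\varphi=0$. By \eqref{Tdecay}, $\Phi=a\varphi$ belongs to $H^b(\R;\fg\otimes\cH)$. It is supported in $[0,\infty)$, and $\om^{1/2}\Phi\in L^2$.

Let $\Phi_h$ be the convolution of $\Phi$ with a mollifier supported in $[h,2h]$, where $h=L_n^{-\theta}$. Put $q=\om^{-3/2}\chi_0(\om/L_n^2)\Phi_h$. Then
\[
\|\Phi-\om^{3/2}q\|\lesssim h^b+L_n^{-1}\lesssim L_n^{-\alpha},\qquad\|q^{(D)}\|_\infty\le C_Dh^{-D-2}.
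\]
Lemma~\ref{zones}(2) with large $D$ gives $\|\Pi_n^\perp a\varphi\|\lesssim L_n^{-\alpha}$. Now \eqref{cloud} follows from \eqref{cloud0} and $1-\Gamma(\Pi_n)\le\dG(\Pi_n^\perp)$.

It remains to show that $R_m\varphi=0$. By \eqref{Tdecay} we also have $\Phi\in H^{\rho/2}(\R)$, and $\frac12<\frac\rho2<1$. Since $\Phi$ vanishes on $(-\infty,0)$, the fractional Hardy inequality gives $\om^{-\rho/2}\Phi\in L^2$. Thus $\|m\cE_t\varphi\|\le2\|m\Phi\|<\infty$. By \eqref{fluxid}, $t\|R_m\varphi\|^2$ is bounded as $t\to\infty$. Hence $R_m\varphi=0$.
\end{proof}

\subsection{Locally non-radiating states}
Let $P_n$ be the orthogonal projection of $\cH$ onto
\[
\Gamma(J_n)^*(\cV\otimes\cF)=\Gamma(\Pi_n)\cV\otimes\cF(\Pi_n^\perp\fh),
\]
and let $Q_n=1-P_n$. These projections act only on the electrons and on $\cF(\fh_n)$. If $P_\cV$ is the projection onto $\cV$, then
\begin{equation}\label{dn}
\|Q_n\eta\|\le d_n(\eta):=\|((1-P_\cV)\otimes1)\Gamma(J_n)\eta\| .
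\end{equation}
By \eqref{cloud}, $d_n(\varphi)\lesssim L_n^{-\alpha}\|\varphi\|$ for $\varphi\in\cV$. Fix $\chi\in C_c^\infty(-\infty,\lambda')$ with $0\le\chi\le1$ and $\chi(H)=1$ on $\cH_\lambda$.

\begin{prop}\label{dark}
Let $X$ be as in Proposition~\ref{comm}(2). For large $n$,
\[
\|Q_{n-1}P_n\|+\|Q_{n-1}\chi(H)P_n\|+\|X\chi(H)P_n\|\lesssim L_n^{-\alpha}.
\]
\end{prop}

\begin{proof}
Choose an orthonormal basis $\varphi_j$ of $\cV$ consisting of eigenvectors. For large $n$, $\|\Gamma(\Pi_n)\varphi\|\ge\frac12\|\varphi\|$ on $\cV$. So every unit vector in $\Ran P_n$ has the form $\sum_jB^{F_j}\varphi_j$ with $\|F_j\|\le2$. It is therefore enough to test the three operators on $B^F\varphi$, where $\|F\|\le1$, $\varphi\in\cV$ is a unit vector, and $H\varphi=\mu\varphi$.

Since $Q_{n-1}$ commutes with $B^F$, we have $\|Q_{n-1}B^F\varphi\|\le d_{n-1}(\varphi)$. This is the first bound.

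For the other two, \eqref{Pia} and \eqref{split} allow us to replace $B^F$ by a far operator $B$. Proposition~\ref{comm}(1) gives
\begin{equation}\label{chiB}
\chi(H)B\varphi=\int_{|r|\le L_n^\theta}\hat\chi(r)e^{-ir\mu}B_r\varphi\,dr+O(L_n^{-\infty}).
\end{equation}
By Proposition~\ref{flux}(2), $X\chi(H)=EX\chi(H)$. Since $X\varphi=0$, Proposition~\ref{comm}(2) gives $\|EXB_r\varphi\|\lesssim L_n^{-\alpha}$. Applying $EX$ to \eqref{chiB} proves the third bound.

For the second bound, put $\Pi=\Pi_{n-1}$, $\Pi'=e^{-ir\om}\Pi_ne^{ir\om}$ and
\[
J'=(\Pi\Pi',\,1-\Pi'\Pi\Pi'):\fh\to\fh\oplus\fh .
\]
This is a contraction. It maps $\Pi'\fh$ into $\fh\oplus\Pi'\fh$, and it maps $(1-\Pi')\fh$ identically into the second summand. Hence $\Gamma(J')B_r=(1\otimes B_r)\Gamma(J')$.

By Lemma~\ref{zones}, $\|\om^{-1/2}(1-\Pi')\Pi\|=O(L_n^{-\infty})$ and $\|\om^{-1/2}\Pi\|\lesssim L_n$. It follows that
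\[
\|\om^{-1/2}(J_{n-1}-J')\om^{-1/2}\|=O(L_n^{-\infty}).
\]
Lemma~\ref{Gamma} now lets us exchange $\Gamma(J_{n-1})$ and $\Gamma(J')$ on the vectors $B_r\varphi$ and $\varphi$. We obtain
\[
d_{n-1}(B_r\varphi)\le d_{n-1}(\varphi)+O(L_n^{-\infty})\lesssim L_n^{-\alpha}.
\]
Together with \eqref{dn} and \eqref{chiB}, this proves the second bound.
\end{proof}

The converse statement is obtained by compactness, at the price of a fixed error.

\begin{prop}\label{rigid}
There is $C$ such that, for all large $n$ and all $\eta\in E\cH$,
\[
\|Q_n\eta\|\le C\cM_n(\eta)+\tfrac1{20}\|\eta\| .
\]
\end{prop}

\begin{proof}
Otherwise there are $n_k\to\infty$ and unit vectors $\eta_k\in E\cH$ with $\cM_{n_k}(\eta_k)\to0$ and $d_{n_k}(\eta_k)\ge\frac1{20}$.

{\bf Step 1: a limit vector.} Apply Lemma~\ref{tight} with $\epsilon=\frac1{40}$, and enlarge $K$ so that its range contains $\cV$. After passing to a subsequence, there are a unit vector $\xi_0\in\Ran K\ominus\cV$, unit vectors $F_k\in\cF$, and $c_0>0$ with
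\[
|\jb{\xi_0\otimes F_k,\Gamma(J_{n_k})\eta_k}|\ge c_0 .
\]
Let $B_k=B^{F_k'}$ be the far operator of level $n_k$ given by \eqref{split}. Then $|\jb{\xi_0,B_k^*\eta_k}|\ge c_0-o(1)$. Along a further subsequence, $B_k^*\eta_k$ converges weakly to a vector $\zeta\notin\cV$.

{\bf Step 2: $\zeta\in E\cH$.} Let $\xi=\xi_{el}\otimes W(f)\Omega$, where $W(f)=e^{i\phi(f)}$ and $f\in C_c^\infty((0,\infty);\fg)$. Such vectors are total in $\cH$. Fix $s$. The operator $(B_k)_s$ commutes with $W(f^s)$, where $f^s=e^{-is\om}\Pi_{n_k}e^{is\om}f$. The Weyl relations and \eqref{field} give
\[
\|(W(f)-W(f^s))(H_f+1)^{-1/2}\|\le C_f\|f-f^s\|_\om=O(L_{n_k}^{-\infty}).
\]
With Proposition~\ref{comm}(1) for $B_k^*$, this yields
\[
\jb{\xi,e^{-isH}\zeta}=\lim_kh_k(s),\qquad h_k(s)=\jb{\xi_{el}\otimes W(f)e^{-isH_f}B_k\Omega,\ e^{-isH}\eta_k}.
\]
The functions $h_k$ are uniformly bounded. Since $H_f\ge0$ and $\eta_k\in E\cH$, each $e^{i\lambda's}h_k(s)$ has a bounded analytic extension to $\operatorname{Im}s>0$. By the Paley--Wiener theorem, $\int\hat\vartheta(s)h_k(s)ds=0$ for all $\vartheta\in C_c^\infty(\lambda',\infty)$. In the limit, $\jb{\xi,\vartheta(H)\zeta}=0$. Hence $\zeta\in E\cH$.

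{\bf Step 3: $\zeta$ does not radiate.} Let $X=\cR$, or $X=\Pi_n\fa$ with $n$ fixed. Then $X\eta_k\to0$. By Proposition~\ref{comm}(2),
\[
EXB_k^*\eta_k=EB_k^*X\eta_k+o(1)\to0.
\]
Since $EX$ is bounded, $EX\zeta=0$. Step 2 and Proposition~\ref{flux}(2) give $X\zeta=0$. Thus $\zeta\in\cV$, a contradiction.
\end{proof}

\section{Iteration over the Scales and the Photon Number Bound}\label{sec:iter}

\subsection{Removing the errors}
The projections $Q_n$ are almost increasing. We first make them exactly increasing.

\begin{lem}\label{nested}
For large $n$ there are orthogonal projections $\hat Q_n\le\hat Q_{n+1}$ with $\|\hat Q_n-Q_n\|\lesssim L_n^{-\alpha}$.
\end{lem}

\begin{proof}
By Proposition~\ref{dark}, $\|Q_{j+1}Q_j-Q_j\|\lesssim L_j^{-\alpha}$. So $S_n=\lim_{j\to\infty}Q_jQ_{j-1}\cdots Q_n$ exists in norm, and $\epsilon_n:=\|S_n-Q_n\|\lesssim L_n^{-\alpha}$. We have $S_n=S_nQ_n$. If $\epsilon_n\le\frac12$, then $S_n$ is bounded below on $\Ran Q_n$, so its range is closed.

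Let $\hat Q_n$ be the projection onto this range. Then $\|(1-\hat Q_n)Q_n\|\le\epsilon_n$ and $\|(1-Q_n)\hat Q_n\|\le2\epsilon_n$. Hence $\|\hat Q_n-Q_n\|\le3\epsilon_n$. The ranges increase, because $S_n=S_{n+1}Q_n$.
\end{proof}

The next inequality is the key estimate. Its right side contains no term $\|\psi\|$.

\begin{thm}\label{poincare}
For $\psi\in\cH_\lambda\cap D(N^{1/2})$,
\[
\|R_m\psi\|\lesssim[m]\,\cM(\psi),\qquad\text{where}\quad\cM(\psi)^2=\|\jb u^{-\beta}\fa\psi\|^2+\|\cR\psi\|^2 .
\]
\end{thm}

\begin{proof}
Let $n_0$ be large. Put $\hat P_n=1-\hat Q_n$ and
\[
q_n=\|\hat Q_n\psi\|,\qquad \mathcal Q=\sum_{n\ge n_0}L_n^{-\alpha}q_n<\infty .
\]
Exact nesting gives $\hat P_n=\sum_{j=n}^{M-1}\hat P_j\hat Q_{j+1}+\hat P_M$. Let $n\ge n_0$, and let $Y$ be a bounded operator with $\|Y\hat P_j\|\le AL_j^{-\alpha}$ for all $j\ge n$. Letting $M\to\infty$, we get
\begin{equation}\label{telescope}
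\|Y\hat P_n\psi\|\le A\sum_{j\ge n}L_j^{-\alpha}q_{j+1}\le2A\mathcal Q .
\end{equation}

For $j>n$ we have $\hat Q_n\le\hat Q_{j-1}$ and $\Pi_n\le\Pi_{j-1}$. So Proposition~\ref{dark}, Lemma~\ref{nested} and \eqref{Pia} give
\begin{equation}\label{hatdark}
\|\hat Q_n\chi(H)\hat P_j\|+\|\Pi_n\fa\chi(H)\hat P_j\|+\|\cR\chi(H)\hat P_j\|\lesssim\ell_n^{1/2}L_j^{-\alpha},\qquad j>n .
\end{equation}

Since $\psi=\chi(H)\psi$, we can write $\psi=\eta+\eta'$, with $\eta=\chi(H)\hat Q_{n+1}\psi$ and $\eta'=\chi(H)\hat P_{n+1}\psi$. By \eqref{telescope} and \eqref{hatdark},
\[
\|\hat Q_n\eta'\|+\cM_n(\eta')\lesssim\ell_n^{1/2}\mathcal Q .
\]
We have $\eta\in E\cH$ and $\|\eta\|\le q_{n+1}$. Proposition~\ref{rigid} and Lemma~\ref{nested} therefore give $\|\hat Q_n\eta\|\le C\cM_n(\eta)+\frac1{10}q_{n+1}$. Using $\cM_n(\eta)\le\cM_n(\psi)+\cM_n(\eta')$, we arrive at
\[
q_n\le C\cM_n(\psi)+\tfrac1{10}q_{n+1}+C\ell_n^{1/2}\mathcal Q,\qquad n\ge n_0,
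\]
with $C$ independent of $n$ and $n_0$. Multiply by $L_n^{-\alpha}$ and sum:
\[
\mathcal Q\le C\sum_{n\ge n_0}L_n^{-\alpha}\cM_n(\psi)+\Big(\frac15+C\sum_{n\ge n_0}L_n^{-\alpha}\ell_n^{1/2}\Big)\mathcal Q .
\]
Since $\alpha>\frac12$, we can fix $n_0$ so that the bracket is at most $\frac12$. By Lemma~\ref{zones}(1) and duality, $\cM_n(\psi)\lesssim\ell_n^\beta\cM(\psi)$. Since $\beta<\alpha$, it follows that $\mathcal Q\lesssim\cM(\psi)$.

Finally, Proposition~\ref{dark} and Lemma~\ref{nested} give $\|R_m\chi(H)\hat P_j\|\lesssim[m]L_j^{-\alpha}$. By \eqref{telescope},
\[
\|R_m\psi\|\le\|R_m\chi(H)\|q_{n_0}+\|R_m\chi(H)\hat P_{n_0}\psi\|\lesssim[m]\mathcal Q .\qedhere
\]
\end{proof}

\subsection{The integrated emission rate}

\begin{thm}\label{smooth}
Let $\psi\in\cH_\lambda\cap D(N^{1/2})$ with $\|\psi\|=1$, and put $\mathcal N=\|(N+1)^{1/2}\psi\|$. Then
\[
\int_0^\infty\|R\psi_t\|^2dt\lesssim\mathcal N,\qquad\int_0^\infty\|R_m\psi_t\|^2dt\lesssim[m]^2\mathcal N^2 .
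\]
\end{thm}

\begin{proof}
Let $f(t)=\|R\psi_t\|^2$ for $t\ge0$, and $f(t)=0$ for $t<0$. This function is bounded. By \eqref{pull}, $\psi_t\in D(N^{1/2})$. By \eqref{fluxid},
\[
\|(\fa\psi_t)^\vee(u)\|\le\|(\fa\psi)^\vee(u-t)\|+1_{u>0}f(t-u)^{1/2}.
\]
Also $\|\cR\psi_t\|^2=\int_0^\infty e^{-2s}f(t+s)ds$. Hence, for $t\ge0$,
\begin{equation}\label{Mconv}
\cM(\psi_t)^2\le f_0(t)+(w*f)(t),
\end{equation}
where $w(u)=C\jb u^{-2\beta}$ and $f_0(t)=2\int\jb{u+t}^{-2\beta}\|(\fa\psi)^\vee(u)\|^2du$. Since $2\beta>1$, we have $w\in L^1$ and $\|f_0\|_{L^1}\lesssim\mathcal N^2$.

For $0<\delta\le1$ split $R=R_{m_1}+R_{m_2}$, where $m_1=\chi_0(\om/\delta)$ and $m_2=1-m_1$. Then $[m_1]\lesssim\delta^{1/2}$ and $[m_2]\lesssim1$. The energy bound gives $\|m_2\cE_t\psi\|\lesssim\delta^{-1/2}$ for all $t$. So, by \eqref{fluxid}, the function $f_2(t)=\|R_{m_2}\psi_t\|^2$ has integral $O(\delta^{-1})$ over $[0,\infty)$.

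Theorem~\ref{poincare} for $m_1$ and \eqref{Mconv} now give
\[
f\le(2f_2+C\delta f_0)1_{t\ge0}+C\delta\,w*f .
\]
Fix $\delta_0\le1$ with $C\delta_0\|w\|_{L^1}\le\frac12$, and let $\delta\le\delta_0$. Iterate the inequality. Because $f$ is bounded, the remainder tends to zero uniformly. The resulting series converges in $L^1$, and
\[
\|f\|_{L^1}\lesssim\delta^{-1}+\delta\mathcal N^2 .
\]
The choice $\delta=\delta_0/\mathcal N$ proves the first claim. Then \eqref{Mconv} gives $\int_0^\infty\cM(\psi_t)^2dt\lesssim\mathcal N^2$. The second claim follows from Theorem~\ref{poincare}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\psi$ and $\mathcal N$ be as in Theorem~\ref{smooth}. Insert that theorem into \eqref{fluxid}, with $m=1$ and with $m=1+\om^{-\rho/2}$. For $t\ge0$ we obtain
\begin{equation}\label{final}
\|\cE_t\psi\|\lesssim\mathcal N^{1/2},\qquad\|(1+\om^{-\rho/2})\cE_t\psi\|\lesssim\mathcal N .
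\end{equation}

For negative times, note that $\cE_{-t}\psi=-e^{-it(H+\om)}\cE_t\psi_{-t}$. The number $\mathcal N'=\|(N+1)^{1/2}\psi_{-t}\|$ is finite by \eqref{pull}. Applying \eqref{final} to $\psi_{-t}$ gives $\mathcal N'\le\mathcal N+C(\mathcal N')^{1/2}$, so $\mathcal N'\lesssim\mathcal N$. Hence \eqref{final} holds for all $t\in\R$.

We now return to $\bH=U^*HU$. By \eqref{PF}, this changes $a$ by $i\Lambda_x$. In the radial representation $\Lambda_x=O(|x|\om^{1/2})$ near $\om=0$. Since $\rho<2$, we have $\|(1+\om^{-\rho/2})\Lambda_x\|\lesssim|x|$. By Proposition~\ref{exp}, the two norms in \eqref{final} and the number $\mathcal N\ge1$ all change by $O(1)$. So \eqref{final} holds with $\bH$ in place of $H$.

The weight $1+\om^{-\rho/2}$ dominates $\om^{-\rho'/2}$ for $0\le\rho'\le\rho$. This justifies our restriction to $1<\rho<2$. For any function $m(\om)$,
\[
\|ma\psi_t\|\le\|ma\psi\|+\|m\cE_t\psi\|.
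\]
The three statements follow by taking $m=1$, $m=\om^{-\rho/2}$ and $m=1_{\om\le\delta}\le\delta^{\rho/2}\om^{-\rho/2}$.\qed

\section{Epilogue: Comments and a Conjecture}

\subsection{The endpoint $\rho=2$}
Let $\mathbf d=\sum_lx_l$, and consider \eqref{pull} for the original Hamiltonian $\bH$. Since $i[\bH,\mathbf d]=2\sum_l(p_l+\phi(G_{x_l}))$, for fixed $t$ we have
\[
\lim_{\om\downarrow0}\om^{-1/2}(\cE_t\psi)(\om)=-i\kappa(0)\,\varepsilon\cdot(e^{it\bH}\mathbf d\psi_t-\mathbf d\psi).
\]
If $\kappa(0)\ne0$ and $e^{it\bH}\mathbf d\psi_t\ne\mathbf d\psi$, then $\om^{-1}\cE_t\psi\notin L^2$. In that case $\dG(\om^{-2})$ cannot have finite expectation in both $\psi$ and $\psi_t$. The restriction $\rho<2$ in \eqref{final} for $\bH$ is therefore sharp.

\subsection{The hypotheses of Faupin and Sigal}
For the model \eqref{model}, the estimate \eqref{Nbound} implies the bound assumed in \cite[(1.11)]{FS}. Since $N\le\dG(\om^{-1})+H_f$, part (2) of Theorem~\ref{main} gives the bound in \cite[(1.12)]{FS} for every state of energy at most $\lambda$ for which it is finite at $t=0$. The photon velocity bounds in \cite[Theorems 1.1 and 1.2]{FS} depend on the growth exponents of these two expectations. Both exponents are zero.

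\subsection{What is not proved}
The constant in Theorem~\ref{main} comes from a compactness argument and is not effective. The proof needs a smooth ultraviolet cutoff, and it says nothing about energies above $\Sigma$. It also does not control higher powers of $N$. The results of \cite{DK1} for the weakly coupled spin-boson model suggest the following.

\begin{conjec}
Under (H1)--(H3), if $\psi\in D(N^j)$ for some integer $j\ge1$, then $\sup_t\|N^j\psi_t\|<\infty$.
\end{conjec}

\end{document}
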